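# Exponentially small splittings and localized eigenfunctions in Sinai billiards with a flat point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Dirichlet Laplacian in a rectangle containing a convex scatterer with a sufficiently flat point, for instance a superellipse $x^8+y^8\le r^8$. Although no part of the boundary focuses rays, we construct quasimodes of frequency $k$ with error $e^{-k^\gamma}$, $\gamma>0$. We deduce that every such table has infinitely many pairs of exponentially close eigenvalues. For almost every height of the rectangle, the corresponding eigenfunctions are exponentially small on a fixed open set.

## 1 Introduction

Let $\mathcal O\subset(0,\pi)\times(0,\infty)$ be a compact convex set with nonempty interior and smooth boundary. Denote by $d$ and $d_+$ the smallest and largest values of $y$ on $\mathcal O$. For $t>d_+$, the *Sinai table* of height $t$ is
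$$\Omega_t=\big((0,\pi)\times(0,t)\big)\setminus\mathcal O .$$
We call $(0,\pi)\times(0,d)$ the *channel*. The eigenfunctions of the table are the solutions of
$$-\Delta u=\lambda^2u,\qquad u|_{\partial\Omega_t}=0,\qquad \|u\|_{L^2(\Omega_t)}=1. \tag{1.1}$$

We ask two questions as $\lambda\to\infty$. How small can $u$ be on a fixed open set? How close can two eigenvalues be, when no symmetry forces them to coincide?

For the first question, unique continuation gives in general only a lower bound $e^{-C\lambda}$. On closed surfaces with Anosov geodesic flow, Dyatlov, Jin and Nonnenmacher [DJN] proved a lower bound independent of $\lambda$. Superpolynomially small mass, and superpolynomially small eigenvalue gaps, are usually produced by elliptic periodic rays or invariant tori. In $\Omega_t$ the boundary is flat or dispersing everywhere, so no periodic ray is elliptic. It is then natural to expect polynomial lower bounds in both questions.

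We show that this expectation is false in both cases.

#### Flat points

We assume that, at its lowest point, $\partial\mathcal O$ has contact of order $2m\ge 8$ with its tangent (see Hypothesis 2.1). An example, with $m=4$, is the analytic and strictly convex scatterer
$$(x-x_0)^8+(y-d-r)^8\le r^8 .$$
We set
$$\gamma_0=\frac1{72\,m(m+1)} .$$
We make no attempt to optimize this exponent.

**Theorem 1.1.** *Suppose that Hypothesis 2.1 holds, and let $0<\gamma<\gamma_0$. There is a sequence $k_p\sim \pi^2p^3/(2d^2)$, independent of $t$, such that the intervals*
$$I_p=\big[k_p^2-e^{-k_p^\gamma},\ k_p^2+e^{-k_p^\gamma}\big] \tag{1.2}$$
*have the following properties.*

1. *For every $t>d_+$ and all large $p$, the interval $I_p$ contains at least two Dirichlet eigenvalues of $\Omega_t$, counted with multiplicity.*
2. *For almost every $t>d_+$ there is $C>0$ such that, for all large $p$, every solution of (1.1) with $\lambda^2\in I_p$ satisfies*
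$$\|u\|_{L^2(\Omega_t\cap\{y>Y\})}\le C\exp\Big(-\frac{Y-d_+}{8t}\,k_p^{\gamma}\Big)\qquad\text{for all }Y\in(d_+,t). \tag{1.3}$$

Thus, for almost every $t$, no estimate $\|u\|_{L^2(\{y>Y\})}\ge c\lambda^{-N}$ holds. The set $\{y>Y\}$ occupies as large a proportion of the table as we wish when $t$ is large. In Section 2 we also deduce that damped waves on these tables may decay only logarithmically.

#### More general tables

The table is not required to have any symmetry. The proof of part 1 uses only the part of the table below the line $y=d+\eta$, where $\eta>0$ is arbitrary. The pairs of eigenvalues therefore survive any modification of the table above this line.

The flatness assumption is essential to the proof. We obtain nothing for a circular scatterer, or for contact of order 4 or 6.

#### Relation to other works

For the dynamics of dispersing billiards we refer to [CM]. Rectangles containing scatterers with flat points on the edges of a channel were studied by Zhang [Zh], who proved polynomial decay of correlations for them. No dynamical result is used below.

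Burq and Zworski [BZ] showed that eigenfunctions of a Sinai billiard have mass bounded below in any neighbourhood of the whole scatterer. Burq, Hassell and Wunsch [BHW] proved a polynomial lower bound for the mass in the wings of the stadium.

In the opposite direction, Hassell [Ha] proved that almost every partially rectangular ergodic billiard fails to be quantum uniquely ergodic. He started from bouncing ball quasimodes, whose error is $O(1)$. Li and Zworski [LZ] recently obtained eigenfunctions of ergodic billiards whose mass tends to zero outside any neighbourhood of the rectangular part. To our knowledge, no superpolynomial rate was known for a dispersing table. Our passage from quasimodes to eigenfunctions follows Hassell's idea of varying the table and applying Hadamard's formula; see also Gomes [Go].

Superpolynomially close pairs of eigenvalues were found by Shnirelman [Sh] for nearly flat tori. There they come from invariant tori exchanged by time reversal. Our pairs also come from time reversal, but they are not attached to stable rays. Related pairs were observed numerically in the kicked rotator by Chirikov and Shepelyansky [CS].

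The confinement comes from the Talbot effect, that is, the self-imaging of a periodic wave. This effect is used in laser resonators [PGB]. Slightly away from exact self-imaging, a wave obeys an effective dynamics whose mass has the sign of the detuning. This idea appears, for the kicked rotator, in the work of Fishman, Guarneri and Rebuzzini [FGR]. Here we show that a wave travelling almost parallel to the channel can be detuned so that a convex scatterer confines it, with exponentially small error. The decay estimates in Section 3 use the method of Combes and Thomas [CT].

#### Structure of the paper

Section 2 contains the precise assumption, the statement on quasimodes, and its consequences. Section 3 gives two results in one variable. The quasimodes are built in Section 4, which ends with the proof of (1.3). Appendix A recalls the standard facts we use.

## 2 Assumptions and statement of the results

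### 2.1 Assumption on the scatterer

**Hypothesis 2.1** (Flat point). *Near a lowest point $(x_0,d)$ of $\mathcal O$, the curve $\partial\mathcal O$ is the graph $y=d+g(x-x_0)$. The function $g$ is even and real analytic, and*
$$g(x)=\alpha x^{2m}+O(x^{2m+2}),\qquad \alpha>0,\quad m\ge4 .$$

By convexity, the lowest point is then unique. For small $s>0$, the part of $\mathcal O$ below the line $y=d+s$ is $\{g(x-x_0)\le y-d\le s\}$.

### 2.2 Statement of the results

Everything rests on the following construction.

**Theorem 2.1.** *Suppose that Hypothesis 2.1 holds. There are $c,C>0$ such that, for every large integer $p$, one can find $k_p\sim\pi^2p^3/(2d^2)$ and a function $v_p$, both independent of $t>d_+$, with the following properties. The function $v_p$ belongs to $C^\infty(\overline{\Omega_t};\mathbb C)$, vanishes on $\partial\Omega_t$, and is supported in $\{y\le d+Ck_p^{-2/3}\}$. Moreover,*
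$$\|v_p\|_{L^2}=1,\qquad \|(\Delta+k_p^2)v_p\|_{L^2}\le e^{-ck_p^{\gamma_0}},\qquad \lim_{p\to\infty}\int v_p^2=0. \tag{2.1}$$

The next statement does not use Hypothesis 2.1. It is proved in Section 4.5.

**Proposition 2.1.** *Let $\gamma>0$, let $k_p\asymp p^3$ be any sequence independent of $t$, and define $I_p$ by (1.2). Then the conclusion of part 2 of Theorem 1.1 holds.*

*Proof that Theorem 2.1 and Proposition 2.1 imply Theorem 1.1.* Only part 1 needs an argument. By (2.1), $\langle v_p,\overline{v_p}\rangle\to0$. So for large $p$ these two functions span a plane, on which
$$\|(\Delta+k_p^2)v\|\le 2e^{-ck_p^{\gamma_0}}\|v\| .$$
Suppose that $I_p$ contains at most one eigenvalue. Then some unit vector $v$ of this plane is orthogonal to the spectral subspace of $I_p$, and hence $\|(\Delta+k_p^2)v\|\ge e^{-k_p^\gamma}$. Since $\gamma<\gamma_0$, this is impossible for large $p$. ∎

Theorem 2.1 also applies to the damped wave equation
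$$(\partial_\tau^2-\Delta+b\,\partial_\tau)u=0,\qquad u|_{\partial\Omega_t}=0,\qquad (u,\partial_\tau u)|_{\tau=0}=(u_0,u_1),$$
where $0\le b\in L^\infty(\Omega_t)$. Let $\phi(T)$ be the supremum of $(\|\nabla u(T)\|^2+\|\partial_\tau u(T)\|^2)^{1/2}$ over all $u_0,u_1\in H^1_0$ with $\|\Delta u_0\|+\|\nabla u_1\|\le1$.

**Corollary 2.1.** *Suppose that Hypothesis 2.1 holds, and that $b$ vanishes on $\{y<d+\eta\}$ for some $\eta>0$. Then, for every $t>d_+$, there is $c>0$ such that*
$$\phi(T)\ge c\,(\log T)^{-1/\gamma_0}\qquad\text{for all large }T .$$

*Proof.* For large $p$ we have $bv_p=0$. Take $(u_0,u_1)=(v_p,ik_pv_p)$, so that $\|\Delta u_0\|+\|\nabla u_1\|\le 3k_p^2$. The evolution is a contraction in the energy norm. By Duhamel's formula, $u-e^{ik_p\tau}v_p$ therefore has energy norm at most $Te^{-ck_p^{\gamma_0}}$ at time $T$. Hence
$$\phi(T)\ge \frac{k_p-1}{3k_p^2}\qquad\text{whenever } T\le e^{ck_p^{\gamma_0}} .$$
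Choose the least such $p$. Since $k_{p+1}/k_p\to1$, we have $k_p\asymp(\log T)^{1/\gamma_0}$. ∎

**Remark 2.1.** The damping may be positive everywhere outside an arbitrarily small neighbourhood of the channel. Even then, Lebeau's general logarithmic decay rate [Le] can be improved at most by changing the power of the logarithm.

## 3 Facts from one-dimensional analysis

### 3.1 A perturbed anharmonic oscillator

Let $H=-\partial_X^2+X^{2m}$ on $L^2(\mathbb R)$, with domain $\{\psi\in H^2(\mathbb R):X^{2m}\psi\in L^2\}$. Its spectrum is discrete. Its lowest eigenvalue $E_0$ is simple and has a positive normalized eigenfunction $\phi_0$. Fix $\rho>0$ smaller than the distance from $E_0$ to the rest of the spectrum, and put $\mathcal I=[E_0-\rho,E_0+\rho]$.

**Proposition 3.1.** *There are $\sigma\in(0,1)$ and $c,C,R_0>0$, depending only on $m$, such that the following holds for $R\ge R_0$.*

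*Let $F_E(X,\Xi)$ be continuous on $\mathcal I\times\{(X,\Xi)\in\mathbb C^2:|X|,|\Xi|\le4R\}$, and holomorphic in $(X,\Xi)$ in the open polydisc. Suppose that $F_E$ is real for real arguments, is even in $X$, and satisfies $|F_E|\le R^{-2}$.*

*Then there are $E\in\mathcal I$ and a function $f$, holomorphic near the strip $|\operatorname{Im}\Xi|\le\sigma$, such that*
$$|f(\Xi)|\le Ce^{-\sigma|\operatorname{Re}\Xi|}\ \text{ in this strip},\qquad \|f\|_{L^2(\mathbb R)}\ge c, \tag{3.1}$$
*and such that, for all real $X$ with $|X|\le R/2$,*
$$\Big|\int_{-R/2}^{R/2}e^{iX\Xi}\big(\Xi^2+X^{2m}-E+F_E(X,\Xi)\big)f(\Xi)\,d\Xi\Big|\le Ce^{-cR}. \tag{3.2}$$

*Proof.* **Step 1: an entire symbol.** Let $P_E$ be the Taylor polynomial of $F_E$ of degree at most $N=\lfloor R\rfloor$ in each variable. By Cauchy's inequalities, the coefficient of $X^j\Xi^l$ has modulus at most $R^{-2}(4R)^{-j-l}$. Hence $|F_E-P_E|\le C2^{-R}$ for $|X|,|\Xi|\le2R$. We also have
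$$\sum_{j\le N}\Big(\frac{|X|}{4R}\Big)^j\le2\max\Big(1,\frac{|X|}{2R}\Big)^N\le 2e^{(|X|-2R)_+/2}.$$
Therefore, on all of $\mathbb C^2$,
$$|P_E(X,\Xi)|\le4R^{-2}\,e^{(|X|-2R)_+/2}\,e^{(|\Xi|-2R)_+/2}.$$

The entire function $\chi(z)=\pi^{-1/2}\int_{-R}^Re^{-(z-s)^2}ds$ is even, and real on $\mathbb R$. It satisfies
$$|\chi(z)|\le e^{(\operatorname{Im}z)^2-(|\operatorname{Re}z|-R)_+^2},\qquad |1-\chi|\le e^{-R^2/4}\ \text{ on }[-R/2,R/2].$$
Set $a_E(X,\Xi)=\chi(X)\chi(\Xi)P_E(X,\Xi)$. Then
$$|a_E-F_E|\le Ce^{-cR}\qquad\text{on }[-R/2,R/2]^2. \tag{3.3}$$
Moreover, for $|\operatorname{Im}X|,|\operatorname{Im}\Xi|\le1$,
$$|a_E(X,\Xi)|\le CR^{-2}e^{-(|\operatorname{Re}X|-2R)_+-(|\operatorname{Re}\Xi|-2R)_+}. \tag{3.4}$$

Write $\hat\psi(\Xi)=\int e^{-iX\Xi}\psi(X)\,dX$. For $z=(z_1,z_2)\in\mathbb C^2$ with $|z_1|,|z_2|<1$, define
$$A_{E,z}\psi(X)=\frac1{2\pi}\int e^{iX\Xi}\,a_E(X+z_1,\Xi-z_2)\,\hat\psi(\Xi)\,d\Xi .$$
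The Hilbert–Schmidt norm of this operator is a constant times the $L^2$ norm of its symbol. By (3.4), it is $O(1/R)$. In this norm, $A_{E,z}$ is holomorphic in $z$ and continuous in $E$.

**Step 2: a real eigenvalue.** Put $H_z=(-i\partial_X-z_2)^2+(X+z_1)^{2m}$. The difference $H_z-H$ is a polynomial in $z$ without constant term, and its coefficients are $H$-bounded. We can therefore fix $\sigma_1\in(0,1)$ such that, for large $R$,
$$\|(H_z+A_{E,z}-H)(H-\zeta)^{-1}\|\le\tfrac12\qquad\text{when } |z_1|,|z_2|\le\sigma_1,\quad|\zeta-E_0|=\rho .$$

By Section A.1, $H_z+A_{E,z}$ has exactly one eigenvalue inside the circle $|\zeta-E_0|=\rho$. Its Riesz projection $\Pi_{E,z}$ has rank one, is uniformly bounded, and is holomorphic in $z$. At $z=0$, the eigenvalue $e(E)$ is continuous in $E$, and $\Pi_{E,0}$ is within $O(1/R)$ of the orthogonal projection on $\phi_0$.

The symbol $a_E$ is real and even in $X$. Hence $H+A_{E,0}$ commutes with the antilinear map $\psi(X)\mapsto\overline{\psi(-X)}$. So $\overline{e(E)}$ is also an eigenvalue inside the circle, which forces $e(E)$ to be real. The continuous map $e:\mathcal I\to\mathcal I$ has a fixed point, and we take $E$ to be such a point.

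Let $G(X)=e^{-X^2/2}$ and $\psi=\Pi_{E,0}G$. Then
$$(H+A_{E,0}-E)\psi=0. \tag{3.5}$$
Since $\langle G,\phi_0\rangle>0$, we have $\|\psi\|\ge c$.

**Step 3: exponential decay.** For real $z$, the unitary operator $T_z\varphi(X)=e^{iz_2X}\varphi(X+z_1)$ conjugates $H+A_{E,0}$ to $H_z+A_{E,z}$. Therefore
$$T_z\psi=\Pi_{E,z}T_zG .$$
The right-hand side is a bounded holomorphic function of $z$ in the polydisc of radius $\sigma_1$, with values in $L^2$. Cauchy's inequalities at $z=0$ give
$$\|X^l\psi\|+\|\partial_X^l\psi\|\le C\,l!\,\sigma_1^{-l}\qquad\text{for all }l .$$
Summing the exponential series, we obtain
$$\|e^{\sigma_1|X|/2}\psi\|+\|e^{\sigma_1|\Xi|/2}\hat\psi\|\le C .$$

Set $f=\hat\psi$. The bound on the first term shows that $f$ is holomorphic and bounded for $|\operatorname{Im}\Xi|\le\sigma_1/4$, and that $\|f'\|_{L^2(\mathbb R)}\le C$. For real $\Xi$, the bound on the second term gives
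$$|f(\Xi)|^2\le2\|f\|_{L^2(\{|s|\ge|\Xi|\})}\|f'\|_{L^2}\le Ce^{-\sigma_1|\Xi|/2}.$$
Apply the two-constants theorem in half-discs of radius $\sigma_1/4$ centred on the real axis. This yields (3.1) for some $\sigma>0$.

Finally, (3.5) says that, for every real $X$,
$$\int_{\mathbb R}e^{iX\Xi}\big(\Xi^2+X^{2m}-E+a_E(X,\Xi)\big)f(\Xi)\,d\Xi=0 .$$
Let $|X|\le R/2$. By (3.1) and (3.4), the region $|\Xi|>R/2$ contributes $O(e^{-cR})$. On the remaining region we use (3.3), and (3.2) follows. ∎

### 3.2 Sums over a fine lattice

Let $R\ge2$ and $0<w\le1/R$. Let $J$ be the largest integer such that $L:=w(J+\frac12)\le R/2$.

**Lemma 3.1.** *Let $h$ be holomorphic near the rectangle $|\operatorname{Re}\Xi|\le R/2$, $|\operatorname{Im}\Xi|\le\sigma$, and suppose that $|h(\Xi)|\le Me^{-\sigma|\operatorname{Re}\Xi|}$ there. For real $X$ with $|X|\le\pi/w$, put*
$$\Sigma(X)=w\sum_{|j|\le J}h(wj)e^{iwjX}.$$
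*Then, with $C$ depending only on $\sigma$,*
$$\Big|\Sigma(X)-\int_{-R/2}^{R/2}h(\Xi)e^{iX\Xi}\,d\Xi\Big|\le CMe^{-\sigma R/2},\qquad |\Sigma(X)|\le CM\big(e^{-\sigma|X|}+e^{-\sigma R/2}\big).$$

*Proof.* Replacing $\Xi$ by $-\Xi$ if necessary, we may assume $X\ge0$. By the residue theorem,
$$\Sigma(X)=\oint\frac{h(\Xi)e^{iX\Xi}}{e^{2\pi i\Xi/w}-1}\,d\Xi ,$$
where the contour is the boundary of $\{|\operatorname{Re}\Xi|\le L,\ |\operatorname{Im}\Xi|\le\sigma\}$.

On the vertical sides $\Xi=\pm L+is$, the factor multiplying $h$ has modulus $e^{-Xs}/(1+e^{-2\pi s/w})\le1$. These sides contribute $O(Me^{-\sigma R/2})$. The lower side contributes $O(Me^{-\pi\sigma/w})$. On the upper side, the denominator is $-1+O(e^{-2\pi\sigma/w})$. Since $1/w\ge R$, we obtain
$$\Sigma(X)=\int_{-L}^Lh(s+i\sigma)e^{iX(s+i\sigma)}\,ds+O(Me^{-\sigma R/2}).$$
This gives the second inequality. The first follows by moving the contour to the real axis, because $|e^{iX\Xi}|\le1$ in the upper half-plane. ∎

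## 4 Proof of Theorem 2.1

We superpose channel modes $e^{i(n+j)x}\sin(\omega(j)y)$ having a common frequency. At height $d$, the phase $d\,\omega(j)$ matters only modulo $\pi$. Since $j$ is an integer, we may add $\pi j^2$ to it. The function $\omega$ is concave, but the parameters can be chosen so that the modified phase is slightly convex. The boundary condition on the scatterer then becomes a small perturbation of the eigenvalue equation for $H$.

Throughout this section, $p$ is a large integer and constants depend only on $\mathcal O$.

### 4.1 Choice of the parameters

Set
$$q=\Big\lceil\frac{p^2+p^{4/3}}2\Big\rceil,\qquad \mu_*=\frac{\pi q}d,\qquad n=\Big\lfloor\frac{\pi p\mu_*}d\Big\rfloor,\qquad \kappa=\pi\Big(1-\frac{p^2}{2q}\Big).$$
Then $\mu_*\asymp p^2$, $n\sim\pi^2p^3/(2d^2)$ and $\kappa\sim\pi p^{-2/3}$. Define $w,\varepsilon>0$ by
$$\varepsilon=\kappa w^{-2}=\alpha\mu_*w^{2m}. \tag{4.1}$$
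With $\nu=\frac1{3(m+1)}$, we find
$$w\asymp p^{-4\nu},\qquad\varepsilon\asymp p^{-2(m-3)\nu},\qquad \frac1{p\,\varepsilon w^3}\asymp p^{-(m-3)\nu}.$$

Put $R=p^{\nu/(8m)}$. Since $m\ge4$ and $\varepsilon w^2=\kappa\le1$,
$$w+\varepsilon+\frac1{pw}+\frac1{p\,\varepsilon w^3}=O(R^{-8m}). \tag{4.2}$$
This is the only place where $m\ge4$ is needed.

We call a quantity *negligible* if it is $O(e^{-cR})$ for some $c>0$. This property is preserved under multiplication by powers of $p$.

For $E\in\mathcal I$, set
$$\mu=\mu_*-\frac{\varepsilon E}d,\qquad k=\sqrt{n^2+\mu^2},\qquad \omega(\xi)=\sqrt{\mu^2-2n\xi-\xi^2}.$$
Thus $(n+\xi)^2+\omega(\xi)^2=k^2$. Only $\mu$, $k$ and $\omega$ depend on $E$.

**Lemma 4.1.** *There is $c_0>0$ such that $\omega$ is holomorphic for $|\xi|\le c_0p$. In this disc, uniformly in $E\in\mathcal I$,*
$$\omega(\xi)=\mu_*\big(1+O(p^{-1}(1+|\xi|))\big) \tag{4.3}$$
*and*
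$$d\,\omega(\xi)=\pi(q-p\xi-\xi^2)+r(\xi),\qquad r(\xi)=-\varepsilon E+\kappa\xi^2+O\big(p^{-1}(|\xi|+|\xi|^3)\big). \tag{4.4}$$

*Proof.* We have $n/\mu^2\asymp p^{-1}$. So for small $c_0$, the inequality $|2n\xi+\xi^2|\le\mu^2/2$ holds on $|\xi|\le2c_0p$. On this larger disc, $\omega$ is holomorphic and $O(p^2)$. Cauchy's inequalities give (4.3), as well as
$$d\,\omega(\xi)=d\mu-\frac{dn}\mu\,\xi-\frac d2\Big(\frac{n^2}{\mu^3}+\frac1\mu\Big)\xi^2+O(p^{-1}|\xi|^3).$$
By our choices, $d\mu=\pi q-\varepsilon E$ and $dn/\mu=\pi p+O(p^{-1})$. Consequently,
$$\frac{d\,n^2}{2\mu^3}=\frac{(dn/\mu)^2}{2d\mu}=\frac{\pi p^2}{2q}+O(p^{-2})=\pi-\kappa+O(p^{-2}).$$
Substituting these values gives (4.4). ∎

### 4.2 Reduction to the anharmonic oscillator

Let $X,\Xi\in\mathbb C$ satisfy $|X|,|\Xi|\le4R$. By (4.2), $wX\to0$ and $\Xi/w=o(p)$. Lemma 4.1, together with (4.1) and (4.2), gives
$$r(\Xi/w)=\varepsilon\big(\Xi^2-E+O(R^{3-8m})\big),\qquad \omega(\Xi/w)\,g(wX)=\varepsilon X^{2m}\big(1+O(R^{1-8m})\big). \tag{4.5}$$
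Both quantities are $O(\varepsilon R^{2m})=o(1)$. Define $F_E$ by
$$\sin\big(r(\Xi/w)+\omega(\Xi/w)\,g(wX)\big)=\varepsilon\big(\Xi^2+X^{2m}-E+F_E(X,\Xi)\big). \tag{4.6}$$
Using (4.5) and $\sin z=z+O(|z|^3)$, we obtain
$$F_E=O(R^{1-6m}+\varepsilon^2R^{6m})=O(R^{1-6m}).$$

The function $F_E$ is holomorphic in $(X,\Xi)$, continuous in $E$, real for real arguments, and even in $X$. So Proposition 3.1 applies for large $p$. From now on, $E$ and $f$ are those given by that proposition, and $k_p$ is the corresponding value of $k$. Note that
$$k_p\sim\frac{\pi^2p^3}{2d^2},\qquad \mu_*\asymp k_p^{2/3},\qquad R\asymp k_p^{\gamma_0}. \tag{4.7}$$

### 4.3 A superposition of channel modes

Let $J$ be as in Section 3.2. Then $J=o(p)$, so $\omega(j)$ is real and comparable to $\mu_*$ for $|j|\le J$. Set $s_j=(-1)^{q-pj-j^2}$ and
$$U(x,y)=w\sum_{|j|\le J}s_j\,f(wj)\,e^{i(n+j)x}\sin(\omega(j)y).$$
This function is $2\pi$-periodic in $x$, vanishes at $y=0$, and satisfies $(\Delta+k_p^2)U=0$. By (3.1), $w\sum_j|f(wj)|\le C$. Hence $U$ is bounded, and each of its derivatives is bounded by a power of $p$.

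Since $q-pj-j^2$ is an integer, (4.4) gives the exact identity
$$U(x,d+s)=e^{inx}\,w\sum_{|j|\le J}f(wj)\,\sin\big(r(j)+\omega(j)s\big)\,e^{ijx}. \tag{4.8}$$

Let $x_1>0$ be the small solution of $g(x_1)=3/\mu_*$. For $|x|\le wR/2$ we have
$$\mu_*g(x)=O(\varepsilon R^{2m})=o(1). \tag{4.9}$$
In particular, $x_1>wR/2$.

**Lemma 4.2.** *The following quantities are negligible, uniformly in the stated ranges:*

1. *$U(x,d+s)$, for $|s|\le3/\mu_*$ and $\operatorname{dist}(x,2\pi\mathbb Z)\ge wR/2$;*
2. *$U(x,d+g(x))$, for $|x|\le x_1$.*

*Proof.* For $|s|\le3/\mu_*$, put
$$h_s(\Xi)=f(\Xi)\sin\big(r(\Xi/w)+\omega(\Xi/w)s\big).$$
By (4.3) and (4.5), the argument of the sine is bounded on the rectangle of Lemma 3.1. So that lemma applies to $h_s$ with $M=O(1)$. By periodicity we may assume $|x|\le\pi$. The right-hand side of (4.8) is then $e^{inx}\Sigma(x/w)$.

The second inequality of Lemma 3.1 proves part 1. It also proves part 2 when $wR/2\le|x|\le x_1$.

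It remains to treat $x=wX$ with $|X|\le R/2$, and $s=g(x)$. By the first inequality of Lemma 3.1 and by (4.6),
$$e^{-inx}U(x,d+g(x))=\varepsilon\int_{-R/2}^{R/2}e^{iX\Xi}\big(\Xi^2+X^{2m}-E+F_E(X,\Xi)\big)f(\Xi)\,d\Xi+O(e^{-cR}).$$
This is negligible by (3.2). ∎

### 4.4 End of the proof of Theorem 2.1

**The boundary conditions.** Define
$$W(x,y)=U(x-x_0,y)-U(-x-x_0,y).$$
This solution of the Helmholtz equation vanishes on the lines $x=0$, $x=\pi$ and $y=0$. For $x\in[0,\pi]$, the distance from $-x-x_0$ to $2\pi\mathbb Z$ is at least $\min(x_0,\pi-x_0)$. Lemma 4.2 and the interpolation inequality of Section A.3 therefore give two facts.

* **(a)** $W$ and $\partial_yW$ are negligible on $\{0\le x\le\pi,\ |x-x_0|\ge wR/2,\ |y-d|\le3/\mu_*\}$.
* **(b)** The function $x\mapsto W(x,d+g(x-x_0))$ and its first two derivatives are negligible on $|x-x_0|\le x_1$.

Choose $\theta\in C^\infty(\mathbb R)$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $|x-x_0|\le x_1$, set
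$$\beta(x)=\theta\big(\mu_*g(x-x_0)-1\big)\,\frac{W(x,d+g(x-x_0))}{d+g(x-x_0)},$$
and extend $\beta$ by zero. Then $\beta$ is smooth, and by (b) it is negligible in $C^2$. Put
$$\tilde v(x,y)=\theta\big(\mu_*(y-d)\big)\,\big(W(x,y)-y\beta(x)\big).$$

This function is supported in $\{y\le d+2/\mu_*\}$ and vanishes on the four walls. On the part of $\partial\mathcal O$ where $y\le d+2/\mu_*$, we have $y\beta(x)=W(x,y)$. Hence $\tilde v$ vanishes on all of $\partial\Omega_t$.

**The error.** Up to negligible terms involving $\beta$,
$$(\Delta+k_p^2)\tilde v=2\mu_*\,\theta'\big(\mu_*(y-d)\big)\,\partial_yW+\mu_*^2\,\theta''\big(\mu_*(y-d)\big)\,W .$$
The right-hand side is supported where $1\le\mu_*(y-d)\le2$. By (4.9), the points of this strip with $|x-x_0|\le wR/2$ lie inside $\mathcal O$. At all other points, (a) applies. So $(\Delta+k_p^2)\tilde v$ is negligible in $L^2(\Omega_t)$.

**The norm.** We have
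$$W=2iw\sum_{|j|\le J}s_jf(wj)\,e^{-i(n+j)x_0}\sin((n+j)x)\sin(\omega(j)y),$$
and $\int_0^d\sin^2(\omega(j)y)\,dy=d/2+O(p^{-2})$. The function $\tilde v$ is bounded, so the region $y>d$ contributes $O(p^{-2})$ to the integrals below. Orthogonality in $x$ gives
$$\int|\tilde v|^2=\pi d\,w^2\sum_{|j|\le J}|f(wj)|^2+O(p^{-2}),$$
$$\int\tilde v^2=-\pi d\,w^2\sum_{|j|\le J}f(wj)^2e^{-2i(n+j)x_0}+O(p^{-2}).$$

Apply Lemma 3.1 to $h(\Xi)=f(\Xi)\overline{f(\overline\Xi)}$ at $X=0$. By (3.1), and since $p^{-2}=o(w)$, we get $\int|\tilde v|^2\asymp w$.

Next, apply it to $h=f^2$, at the point $X\in[-\pi/w,\pi/w]$ such that $wX\equiv-2x_0$ modulo $2\pi$. Since $0<x_0<\pi$, we have $|X|\ge c/w$. The sum in the second formula is thus negligible, and $\int\tilde v^2=o(w)$.

In view of (4.7), the function $v_p=\tilde v/\|\tilde v\|_{L^2}$ has all the properties stated in Theorem 2.1. ∎

### 4.5 Proof of Proposition 2.1

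Fix $d_+<t_0<t_1$. It suffices to treat almost every $t\in[t_0,t_1]$. Write $\delta_p=e^{-k_p^\gamma}$.

**Smallness on the top wall.** Let $E_l(t)$ and $u_l(t)$ be the analytic eigenvalue branches and eigenfunctions of Section A.2. Set
$$\Phi_p(t)=\sum_l\mathbf 1_{I_p}(E_l(t))\,|E_l'(t)| .$$
Each branch is nonincreasing, so each term has integral at most $2\delta_p$ over $[t_0,t_1]$. A branch that meets $I_p$ satisfies $E_l(t_1)\le k_p^2+1$. By comparison with the full rectangle, there are $O(k_p^2)$ such branches. Hence
$$\int_{t_0}^{t_1}\Phi_p(t)\,dt\le Ck_p^2\delta_p .$$

The series $\sum_pk_p^2\delta_p^{1/2}$ converges. By Markov's inequality and the Borel–Cantelli lemma, almost every $t$ satisfies $\Phi_p(t)\le\delta_p^{1/2}$ for all large $p$. Fix such $t$ and $p$.

Let $u$ solve (1.1) with $\lambda^2\in I_p$. Expand $u$ in those $u_l(t)$ for which $E_l(t)=\lambda^2$. Hadamard's formula (A.1) and the Cauchy–Schwarz inequality give
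$$\int_0^\pi|\partial_yu(x,t)|^2\,dx\le\Phi_p(t)\le\delta_p^{1/2}. \tag{4.10}$$

**Smallness above the scatterer.** In the strip $d_+<y<t$ we have
$$u(x,y)=\sum_{j\ge1}c_j\,\varphi_j(t-y)\sin(jx),\qquad \varphi_j''=(j^2-\lambda^2)\varphi_j,\quad\varphi_j(0)=0,\quad\varphi_j'(0)=1 .$$
By (4.10), $\sum_j|c_j|^2\le\delta_p^{1/2}$. Put $\Lambda=k_p^\gamma/(8t)$.

If $j^2-\lambda^2\le\Lambda^2$, then $|\varphi_j(s)|\le te^{\Lambda t}=t\delta_p^{-1/8}$ for $0\le s\le t$. The sum of these terms has $L^2$ norm $O(\delta_p^{1/8})$ in the strip.

If $j^2-\lambda^2>\Lambda^2$, then $\varphi_j(s)=\sinh(\tau_js)/\tau_j$ with $\tau_j>\Lambda$. With $\eta=Y-d_+$, this implies
$$\varphi_j(s)\le e^{-\Lambda\eta}\varphi_j(s+\eta)\qquad\text{for } s\ge0 .$$
By orthogonality in $x$, the sum of these terms has norm at most $e^{-\Lambda\eta}\|u\|_{L^2}=e^{-\Lambda\eta}$ on $\{y>Y\}$.

Since $\eta<t$, we have $\delta_p^{1/8}\le e^{-\Lambda\eta}$. This proves (1.3). ∎

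## Appendix A. Review of standard facts

### A.1 Riesz projections

Let $H$ be self-adjoint, and let $\mathcal C$ be a circle in its resolvent set which encloses one simple eigenvalue and no other point of the spectrum. Let $B$ be an operator defined on the domain of $H$, such that
$$b_0:=\sup_{\zeta\in\mathcal C}\|B(H-\zeta)^{-1}\|\le\tfrac12 .$$
Then $\mathcal C$ encloses exactly one point of the spectrum of $H+B$, and this point is a simple eigenvalue. The associated projection
$$\Pi(B)=\frac1{2\pi i}\oint_{\mathcal C}(\zeta-H-B)^{-1}d\zeta$$
satisfies $\|\Pi(B)-\Pi(0)\|\le Cb_0$. If $B(H+i)^{-1}$ depends continuously, or holomorphically, on parameters, then so do the projection and the eigenvalue. See [Ka, Chapters IV and VII].

### A.2 Hadamard's formula

Choose $0\le\vartheta\in C_c^\infty((d_+,t_0))$ with integral one. For $t\ge t_0$, the table $\Omega_t$ is isometric to $\Omega_{t_0}$ equipped with the metric $dx^2+(1+(t-t_0)\vartheta(y))^2dy^2$. The Dirichlet Laplacians thus form, up to unitary equivalence, a self-adjoint holomorphic family with compact resolvent.

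By [Ka, Chapter VII, §3], there are real analytic functions $E_l(t)$ on $[t_0,t_1]$ and, for each $t$, an orthonormal basis of eigenfunctions $u_l(t)$ with eigenvalues $E_l(t)$, such that Hadamard's formula holds:
$$E_l'(t)=-\int_0^\pi\big|\partial_yu_l(t)\big|^2_{\,y=t}\,dx . \tag{A.1}$$
See [Ha, §2] for this argument.

### A.3 Interpolation

Let $h$ be a $C^3$ function on an interval of length $\ell$. For $0<\tau\le\ell$, Taylor's formula gives
$$\tau\|h'\|_\infty+\tau^2\|h''\|_\infty\le C\big(\|h\|_\infty+\tau^3\|h'''\|_\infty\big),$$
with an absolute constant $C$. Suppose that $\|h\|_\infty=O(e^{-cR})$, and that $1/\ell$ and $\|h'''\|_\infty$ are bounded by powers of $p$. Taking $\tau=e^{-cR/3}$ shows that $h'$ and $h''$ are negligible.

## References

[BHW] N. Burq, A. Hassell, J. Wunsch, *Spreading of quasimodes in the Bunimovich stadium*, Proc. Amer. Math. Soc. 135 (2007).

[BZ] N. Burq, M. Zworski, *Eigenfunctions for partially rectangular billiards*, arXiv:math/0312098.

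[CM] N. Chernov, R. Markarian, *Chaotic Billiards*, Amer. Math. Soc., 2006.

[CS] B. V. Chirikov, D. L. Shepelyansky, *Shnirelman peak in level spacing statistics*, Phys. Rev. Lett. 74 (1995).

[CT] J.-M. Combes, L. Thomas, *Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators*, Comm. Math. Phys. 34 (1973).

[DJN] S. Dyatlov, L. Jin, S. Nonnenmacher, *Control of eigenfunctions on surfaces of variable curvature*, J. Amer. Math. Soc. 35 (2022).

[FGR] S. Fishman, I. Guarneri, L. Rebuzzini, *Stable quantum resonances in atom optics*, Phys. Rev. Lett. 89 (2002).

[Go] S. Gomes, *Percival's conjecture for the Bunimovich mushroom billiard*, Nonlinearity 31 (2018).

[Ha] A. Hassell, *Ergodic billiards that are not quantum unique ergodic*, with an appendix by A. Hassell and L. Hillairet, Ann. of Math. 171 (2010).

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, 2nd ed., Springer, 1976.

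[Le] G. Lebeau, *Équation des ondes amorties*, in Algebraic and Geometric Methods in Mathematical Physics, Kluwer, 1996.

[LZ] Z. Li, M. Zworski, *Bouncing-ball modes in ergodic billiards*, arXiv:2609.36501.

[PGB] M. Piché, P. Godin, P.-A. Bélanger, *Self-imaging laser resonators using the Talbot effect*, Proc. SPIE 1224 (1990).

[Sh] A. I. Shnirelman, *The asymptotic multiplicity of the spectrum of the Laplace operator*, Uspekhi Mat. Nauk 30 (1975).

[Zh] H.-K. Zhang, *Decay of correlations for billiards with flat points I: channel effect*, arXiv:1605.06639.
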